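\documentclass[a4paper,reqno,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Critical mass for the cubic NLS on the torus]
{The critical mass for the focusing cubic NLS on the three-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing cubic Schr\"odinger equation
\[
i\partial_t u+\Delta u+|u|^2u=0
\]
on a rectangular three-dimensional torus with shortest period $\ell_1$. Let $M_*=\ell_1\|Q\|_{L^2(\R^2)}^2$, where $Q$ is the ground state of the cubic NLS in the plane. Below the mass $M_*$, we show that mass and energy control the time averages of the $H^1$ norm of every global solution, and that every solution with sufficiently negative energy blows up in finite time. No symmetry or localization of the data is assumed. We also show that the control of time averages fails at the mass $M_*$.
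\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

This paper is concerned with the Cauchy problem
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u+|u|^2u=0,\\
u(0)=u_0\in H^1(\T),
\end{cases}
\end{equation}
on the torus $\T=\R^3/(\ell_1\Z\times\ell_2\Z\times\ell_3\Z)$, where $0<\ell_1\le\ell_2\le\ell_3$. The problem is locally well-posed \cite{Bo93,Bo07,GOW}, and the flow conserves the mass and the energy
\[
M(u)=\|u\|_{L^2}^2,\qquad E(u)=\frac12\|\nabla u\|_{L^2}^2-\frac14\|u\|_{L^4}^4 .
\]
The equation is mass supercritical. However small the mass is, these two quantities do not control the $H^1$ norm of a function. One may still ask whether they control it along a solution which exists for a long time, and in particular whether a very negative energy forces blow-up.

On $\R^3$, negative energy implies finite time blow-up for data of finite variance by the virial argument of Glassey \cite{Gl}, and for radial data by the localized argument of Ogawa and Tsutsumi \cite{OT91}. Mixed assumptions were treated by Martel \cite{Ma}. For general data, Holmer and Roudenko \cite{HR10} proved that the solution is unbounded in $H^1$ and conjectured that its lifespan is finite. Their conjecture has just been settled by B. Yang. For negative energy his result reads as follows.

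\begin{theorem}[Euclidean blow-up, \cite{Ya}]\label{ThEucl}
Every solution of the focusing cubic NLS on $\R^3$ with data in $H^1(\R^3)$ and negative energy blows up in finite time.
\end{theorem}

Other powers are considered in \cite{A1,A2}. On the torus Theorem \ref{ThEucl} is false, since the solutions $ce^{i|c|^2t}$ have negative energy. Moreover, there is no room at infinity in which to truncate the virial weight. The theorem of Kavian \cite{Ka} on star-shaped domains covers the solutions of \eqref{NLS} which are odd in each variable. For the mass critical problem on tori of dimension one and two we refer to \cite{OT90,An,BGT}. To our knowledge, no blow-up criterion and no a priori $H^1$ bound in terms of $M$ and $E$ alone has been available for general solutions of \eqref{NLS}.

Our aim is to find the exact range of masses in which such a bound holds. It is determined by a two-dimensional object. Let $Q$ be the positive radial $H^1$ solution of
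\[
-\Delta Q+Q=Q^3\quad\text{in }\R^2,
\]
and set
\[
m_Q=\|Q\|_{L^2(\R^2)}^2,\qquad M_*=\ell_1m_Q .
\]
Thus $M_*$ is the mass of a thin filament with cross section $Q$ which follows a shortest closed geodesic of $\T$. Filaments of this kind also appear in the solutions on $\R^3$ which blow up on a circle \cite{HR11,Zw}. On the torus they need not collapse, and this gives our first result.

\begin{theorem}[Failure of uniform bounds at the critical mass]\label{ThFail}
There are global smooth solutions $u_n$ of \eqref{NLS} with
\[
M(u_n)\nearrow M_*,\qquad \sup_n|E(u_n)|<\infty\qquad\text{and}\qquad \inf_{t\in\R}\|\nabla u_n(t)\|_{L^2}\to\infty .
\]
\end{theorem}

Our main result says that there is no obstruction at any smaller mass.

\begin{theorem}[Bounds and blow-up below the critical mass]\label{ThMain}
Let $0<M_0<M_*$. There are positive constants $E_0,C_1,C_2$, depending only on $M_0$ and $\T$, with the following property. If $u$ solves \eqref{NLS} on $[t_1,t_2]$ and $M(u)\le M_0$, then, with $T=t_2-t_1$,
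\begin{equation}\label{Main}
\int_{t_1}^{t_2}(t-t_1)^2(t_2-t)^2\|\nabla u(t)\|_{L^2}^2\,dt\le C_1T^3+C_2\big(E(u)+E_0\big)T^5 .
\end{equation}
In particular, the following holds for every $u_0\in H^1(\T)$ with $M(u_0)\le M_0$, where $C=C(M_0,\T)$.
\begin{itemize}
\item[(i)] If $E(u_0)<-E_0$, then $u$ blows up in finite time in both time directions. The length of its lifespan is at most $C(|E(u_0)|-E_0)^{-1/2}$.
\item[(ii)] If $u$ is global forward in time, then
\[
\sup_{t\ge1}\int_t^{t+1}\|\nabla u(s)\|_{L^2}^2\,ds\le C\big(1+|E(u_0)|\big).
\]
\end{itemize}
\end{theorem}

By the two theorems, the bound in (ii) holds if and only if $M_0<M_*$. For data which do not depend on $x_1$, the condition $M<M_*$ is the mass condition of Weinstein \cite{We} for the planar cubic equation. The point is that the same number governs all solutions of the supercritical equation.

The proof uses two virial estimates, and in both of them the vector field depends on the solution. The first one holds for any mass. Its vector field is built scale by scale, and has divergence close to $2$ wherever $u$ is large. The resulting virial is almost a multiple of the energy, so the estimate is not coercive. It does, however, control one directional derivative of $u$ at each point. The second estimate uses the marginals of $|u|^2$ on three circles. Their mean values are less than $m_Q$ exactly when $M<M_*$, and this yields coercivity up to the Fisher information of the marginals. We then show that, after a small random bending of the fibers, this Fisher information is bounded by the directional derivative which the first estimate controls.

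Both vector fields are nonlinear truncations of interaction Morawetz weights, which were introduced in \cite{CKSTT}. The version for one-dimensional marginals is due to Planchon and Vega \cite{PV}, and a virial method based on projections underlies the Euclidean results of \cite{Ya,A1}. Truncations which depend on the solution were used for scattering problems in \cite{Do,SZ}. None of these results is needed below.

\begin{remark}
The optimality of $M_*$ refers to \eqref{Main} and (ii). We do not know whether (i) remains true for $M_0\ge M_*$. Also, (ii) excludes $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to\infty$, but it does not exclude growth along a sparse sequence of times.
\end{remark}

The paper is organized in the following way. Section \ref{S:preli} collects the local theory, two variational inequalities, the virial identity and some heat kernel bounds. The two virial estimates are proved in Section \ref{S:multi} (Proposition \ref{PropA}) and Section \ref{S:marg} (Proposition \ref{PropB}). In Section \ref{S:main} we estimate the Fisher information and obtain Theorem \ref{ThMain}. Theorem \ref{ThFail} is proved in Section \ref{S:fail}.

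\textbf{Notations.} The torus and the number $M_0\in(0,M_*)$ are fixed. The constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $\T$ and $M_0$. Any further dependence is shown by a subscript. Functions on $\T$ are identified with periodic functions on $\R^3$, and integrals in $x$ are taken over $\T$. We put
\[
K=K(u)=\|\nabla u\|_{L^2}^2,\qquad P=P(u)=\|u\|_{L^4}^4,
\]
so that $P=2K-4E$, and
\[
\rho=|u|^2,\qquad J=2\IM(\bar u\nabla u),\qquad F=|u||\nabla u| .
\]
Both $|J|$ and $|\nabla\rho|$ are at most $2F$. For a real matrix $A$ we write
\[
A[\nabla u]=\sum_{j,k}A_{jk}\RE(\partial_j\bar u\,\partial_ku).
\]
The Hardy--Littlewood maximal operator is denoted by $\mathcal M$.

\section{Preliminaries}\label{S:preli}

\subsection{Local theory}

We use the following facts from \cite{Bo93,Bo07,GOW}.

\begin{proposition}\label{LWP}
For $u_0\in H^1(\T)$, problem \eqref{NLS} has a maximal solution $u\in C(I;H^1(\T))$, and $\|u(t)\|_{H^1}\to\infty$ at each finite endpoint of $I$. On compact subintervals of $I$ the solution depends continuously on $u_0$. If $u_0$ is smooth, then $u$ is smooth on $I\times\T$.
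\end{proposition}

Hence it is enough to prove \eqref{Main} for smooth solutions. From now until the end of Section \ref{S:main}, $u$ is a smooth solution with $0<M(u)\le M_0$.

\subsection{Variational inequalities}

The sharp Gagliardo--Nirenberg inequality in the plane is
\begin{equation}\label{GN}
\|v\|_{L^4(\R^2)}^4\le\frac2{m_Q}\|v\|_{L^2}^2\|\nabla v\|_{L^2}^2 ,
\end{equation}
with equality only for multiples of translated and dilated copies of $Q$; see \cite{We,Kw}. Rescaling one variable and optimizing, we obtain
\begin{equation}\label{GNa}
\|v\|_{L^4(\R^2)}^4\le\frac4{m_Q}\|v\|_{L^2}^2\|\partial_1v\|_{L^2}\|\partial_2v\|_{L^2}.
\end{equation}
We shall apply \eqref{GNa} on three families of surfaces at once. The next lemma combines the three bounds without loss.

\begin{lemma}\label{Alg}
Let $0<\omega\le1$, $p\ge0$, $y\in[0,\infty)^3$ and $s\in[0,2]^3$. Suppose that $p\le\omega(2-s_j)y_ky_l$ whenever $s_j>0$ and $\{j,k,l\}=\{1,2,3\}$. Then
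\[
\sum_{j=1}^3s_j(p-y_j^2)\le\frac\omega2|y|^2 .
\]
\end{lemma}

\begin{proof}
Since $0\le s_j(2-s_j)\le\min(1,2s_j)$, we have
\[
s_j(p-y_j^2)\le\omega s_j(2-s_j)\big(y_ky_l-\tfrac12y_j^2\big)\le\omega\big(y_ky_l-\tfrac12y_j^2\big)_+ .
\]
It remains to see that the sum of any one, two or three of the numbers $y_ky_l-\frac12y_j^2$ is at most $\frac12|y|^2$. For one or three of them this follows from $2y_ky_l\le y_k^2+y_l^2$. For two of them,
\[
y_3(y_1+y_2)-\tfrac12(y_1^2+y_2^2)\le\tfrac12y_3^2+y_1y_2\le\tfrac12|y|^2 .\qedhere
\]
\end{proof}

\subsection{Virial identity}

The local conservation laws of \eqref{NLS} are
\[
\partial_t\rho+\dv J=0,\qquad
\partial_tJ_k=-4\sum_l\partial_l\RE(\partial_k\bar u\,\partial_lu)+\partial_k\Delta\rho+\partial_k|u|^4 .
\]
Therefore, for every vector field $b\in W^{2,\infty}(\T;\R^3)$,
\begin{equation}\label{Virial}
\int b\cdot\partial_tJ=4\int Db[\nabla u]-\int(\dv b)|u|^4+\int\nabla\dv b\cdot\nabla\rho .
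\end{equation}

\subsection{Heat kernel estimates}

Let $\Gamma_\tau(x)=(4\pi\tau)^{-3/2}e^{-|x|^2/4\tau}$ and $f_\tau=\Gamma_\tau*\rho>0$. For $0<\sigma\le\tau$, $0\le k\le2$ and fixed $c\ge0$,
\begin{equation}\label{Heat}
\Gamma_\sigma\le\Big(\frac\tau\sigma\Big)^{3/2}\Gamma_\tau,\qquad
e^{c|x|/\sqrt\tau}|\nabla^k\Gamma_\tau|\le C_c\,\tau^{-k/2}\Gamma_{2\tau},\qquad
\nabla^2\Gamma_\tau\ge-\frac{\Gamma_\tau}{2\tau}I .
\end{equation}
The first two bounds will often be used without comment. The following lemma is a consequence of the classical formula for the dissipation of Fisher information; see for instance \cite{Vi}.

\begin{lemma}\label{Square}
Let $S_\tau=|\nabla^2f_\tau|^2/f_\tau$. Then $\int_0^\infty\int S_\tau\,dx\,d\tau\lesssim K$.
\end{lemma}

\begin{proof}
Write $f=f_\tau=e^\phi$. By Cauchy--Schwarz, $|\nabla f|^2\le4f\,\Gamma_\tau*|\nabla u|^2$, so $\int f|\nabla\phi|^2\le4K$. Moreover,
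\[
\frac{d}{d\tau}\int f|\nabla\phi|^2=-2\int f|\nabla^2\phi|^2 .
\]
Thus $\int_0^\infty\int f|\nabla^2\phi|^2\le2K$. An integration by parts gives
\[
\int f|\nabla\phi|^4=-\int f\dv(|\nabla\phi|^2\nabla\phi)\lesssim\int f|\nabla^2\phi||\nabla\phi|^2,
\]
and hence $\int f|\nabla\phi|^4\lesssim\int f|\nabla^2\phi|^2$. We conclude since $\nabla^2f=f(\nabla^2\phi+\nabla\phi\otimes\nabla\phi)$.
\end{proof}

\section{A multiscale virial estimate}\label{S:multi}

Here we prove the first virial estimate. The hypothesis $M_0<M_*$ plays no role in this section.

\begin{proposition}\label{PropA}
Let $0<\delta<1$. There exist a $C^1$ function $Y(t)$ and a continuous field of symmetric matrices $A(t,x)$, of class $C^1$ in $x$, such that
\begin{equation}\label{Aprop}
|Y|\lesssim K^{1/2},\qquad A\ge0,\qquad\frac12\le\tr A\le4,\qquad\int\rho|\nabla A|^2\le\delta K,
\end{equation}
and
\begin{equation}\label{Ader}
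Y'\le4K-2P-4\int A[\nabla u]+\delta(K+P)+C_\delta .
\end{equation}
\end{proposition}

We first construct the vector field. Set $\gamma=1-\delta/8$, and let $N$ be a large number to be chosen at the end. The implicit constants below do not depend on $\delta$ or $N$. For $\tau\ge0$ define
\[
p_\tau=\tau^\gamma f_\tau,\qquad U_\tau=1+\int_{\min(\tau,1)}^1p_\sigma\frac{d\sigma}\sigma,\qquad a_\tau=\frac1{N^2U_{N\tau}} .
\]
The function $U_\tau$ behaves like a Riesz potential of $\rho$, truncated at distance $\sqrt\tau$. The factor $N$ in $U_{N\tau}$ makes $a_\tau$ vary slowly at that distance. Next, let
\[
q_\tau=\frac\tau\gamma\,\partial_\tau\log a_\tau=\mathbf 1_{\{N\tau<1\}}\frac{p_{N\tau}}{\gamma U_{N\tau}},\qquad
h_\tau=a_\tau p_\tau(1+q_\tau),
\]
and
\[
W_\tau=\int_{\min(\tau,1)}^1h_\sigma\frac{d\sigma}\sigma .
\]
Fix a smooth nondecreasing function $\chi$ on $[0,\infty)$ with $\chi(0)=0$ and $\chi=1$ on $[2,\infty)$. We set
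\[
\alpha_\tau=\chi'(W_\tau)a_\tau,\qquad\beta_\tau=e^{-W_\tau}a_\tau,
\]
and
\begin{equation}\label{Defb}
b=-2\int_0^1\alpha_\tau\nabla p_\tau\,d\tau,\qquad B=-2\int_0^1\alpha_\tau\nabla^2p_\tau\,d\tau .
\end{equation}
The functions $U_\tau$ and $W_\tau$ are nonincreasing in $\tau$, while $a_\tau$ and $\beta_\tau$ are nondecreasing. Also $0\le\alpha_\tau\lesssim\beta_\tau\le a_\tau$.

Since $u$ is smooth, every derivative of $p_\tau$ in $(t,x)$ is bounded by a multiple of $\tau^\gamma$, locally uniformly in $t$. Together with the bounds below, this justifies differentiation under the integrals. In particular $b$ is $C^1$ in $t$ and $C^2$ in $x$, and $B$ is $C^1$ in $x$.

\begin{lemma}\label{Size}
If $N$ is large, then for $0<\tau\le2$, $1\le c\le4$ and $k=1,2$,
\begin{gather}
p_{c\tau}\lesssim U_\tau,\qquad a_\tau U_\tau\lesssim N^{-5/4},\label{S1}\\
|\nabla^k\alpha_\tau|\lesssim N^{-1/2}\tau^{-k/2}\beta_\tau,\qquad\beta_\tau(x)\le e^{|x-y|/\sqrt\tau}\beta_\tau(y),\label{S2}\\
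\int_0^2\beta_\tau p_{c\tau}\frac{d\tau}\tau\lesssim1.\label{S3}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{Heat}, $p_\sigma\le(\tau/\sigma)^{3/4}p_\tau$ for $\sigma\le\tau$. The mass bound gives $p_\sigma\lesssim1$ for $\frac12\le\sigma\le8$. If $c\tau\le\frac12$, then $p_{c\tau}\lesssim\int_{c\tau}^{2c\tau}p_\sigma\frac{d\sigma}\sigma\le U_\tau$. This proves the first part of \eqref{S1}. For $\tau\le1$ and $\tau'=\min(N\tau,1)$,
\[
U_\tau-U_{\tau'}\le p_{\tau'}\int_\tau^{\tau'}\Big(\frac{\tau'}\sigma\Big)^{3/4}\frac{d\sigma}\sigma\lesssim N^{3/4}U_{N\tau}.
\]
This proves the second part, which is trivial for $\tau\ge1$.

We have $|\nabla^kp_\tau|\lesssim\tau^{-k/2}p_{2\tau}$. Hence, for $\tau\le1$,
\[
|\nabla^kp_\tau|+|\nabla^kU_\tau|\lesssim\tau^{-k/2}U_\tau .
\]
It follows that $0\le q_\tau\lesssim1$ and
\[
|\nabla^ka_\tau|\lesssim(N\tau)^{-k/2}a_\tau,\qquad|\nabla^kq_\tau|\lesssim\tau^{-k/2},\qquad|\nabla^kh_\tau|+|\nabla^kW_\tau|\lesssim N^{-5/4}\tau^{-k/2}.
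\]
The derivatives of $\chi$ are supported in $[0,2]$, so the first part of \eqref{S2} follows. We also get $|\nabla\log\beta_\tau|\lesssim(N\tau)^{-1/2}$, which gives the second part for large $N$.

Finally, $\beta_\tau\le\beta_{c\tau}$ and $a_\sigma p_\sigma\le h_\sigma$. Therefore the integral in \eqref{S3} is at most
\[
\int_0^8\beta_\sigma p_\sigma\frac{d\sigma}\sigma\le\int_0^1e^{-W_\sigma}h_\sigma\frac{d\sigma}\sigma+C\le1+C .\qedhere
\]
\end{proof}

We record two bounds for repeated use. By \eqref{S2} and \eqref{Heat},
\begin{equation}\label{Move}
\tau^\gamma\,\Gamma_{2\tau}*(\beta_\tau\rho)\lesssim\beta_\tau p_{4\tau}.
\end{equation}
Moreover, for all $\lambda>0$,
\begin{equation}\label{Swap}
F(x)F(y)\le\lambda\rho(y)|\nabla u(x)|^2+\lambda^{-1}\rho(x)|\nabla u(y)|^2 .
\end{equation}
Taking $\lambda=1$ and using \eqref{Move} and \eqref{S3}, we find
\begin{equation}\label{Bilinear}
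\int_0^1\tau^\gamma\int\beta_\tau F\,(\Gamma_{2\tau}*F)\,dx\,\frac{d\tau}\tau\lesssim K .
\end{equation}

\begin{lemma}\label{Comm}
Let $V=J$ or $V=\nabla\rho$. Then
\begin{multline*}
\int_0^1\tau^\gamma\int\alpha_\tau V\cdot\nabla(\Gamma_\tau*\dv V)\,dx\,d\tau\\
=-\int_0^1\tau^\gamma\int\alpha_\tau|\Gamma_{\tau/2}*\dv V|^2dx\,d\tau+O(N^{-1/2}K).
\end{multline*}
\end{lemma}

\begin{proof}
The inner integral on the left equals
\[
-\int\big(\Gamma_{\tau/2}*\dv(\alpha_\tau V)\big)\big(\Gamma_{\tau/2}*\dv V\big).
\]
At a point $z$, the first factor differs from $\alpha_\tau\,\Gamma_{\tau/2}*\dv V$ by
\[
\int_{\R^3}\big(\alpha_\tau(x)-\alpha_\tau(z)\big)\nabla\Gamma_{\tau/2}(z-x)\cdot V(x)\,dx .
\]
By \eqref{S2}, $|\alpha_\tau(x)-\alpha_\tau(z)|\lesssim N^{-1/2}e^{2|x-z|/\sqrt\tau}\beta_\tau(x)$. So this difference is $O((N\tau)^{-1/2}\,\Gamma_\tau*(\beta_\tau F))$. Since $|\Gamma_{\tau/2}*\dv V|\lesssim\tau^{-1/2}\Gamma_\tau*F$, the total error is bounded by $N^{-1/2}$ times the left side of \eqref{Bilinear}.
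\end{proof}

\begin{lemma}\label{Errors}
We have
\[
\int\partial_tb\cdot J+\int\nabla\dv b\cdot\nabla\rho\le CN^{-1/8}K .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} The second integral. For $k=1,2$ we have
\[
|\nabla^kp_\tau|\lesssim\tau^{\gamma-(k-1)/2}\,\Gamma_{2\tau}*F .
\]
By \eqref{S2} and \eqref{Bilinear}, the terms of $\nabla\dv b$ in which a derivative falls on $\alpha_\tau$ contribute $O(N^{-1/2}K)$. By Lemma \ref{Comm} with $V=\nabla\rho$, the remaining term contributes
\[
2\int_0^1\tau^\gamma\int\alpha_\tau|\Delta f_{\tau/2}|^2dx\,d\tau+O(N^{-1/2}K).
\]
Now $\tau^\gamma\alpha_\tau f_{\tau/2}\lesssim a_\tau p_\tau\lesssim N^{-5/4}$. Lemma \ref{Square} shows that the whole expression is $O(N^{-1/2}K)$.

\textbf{Step 2.} The time derivative of $\alpha_\tau$. Put
\[
j_\sigma=\sigma^{\gamma-1/2}\,\Gamma_{2\sigma}*F,\qquad D_\tau=\int_{\min(\tau,2)}^2\frac{j_\sigma}{U_\sigma}\frac{d\sigma}\sigma .
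\]
Since $\partial_tp_\tau=-\tau^\gamma\,\Gamma_\tau*\dv J$, we have $|\partial_tp_\tau|\lesssim j_\tau\lesssim\int_\tau^{2\tau}j_\sigma\frac{d\sigma}\sigma$. By the monotonicity of $U$,
\[
|\partial_tp_\tau|+|\partial_tU_\tau|\lesssim U_\tau D_\tau\qquad\text{for }\tau\le1 .
\]
Using \eqref{S1}, we deduce that $|\partial_ta_\tau|\lesssim a_\tau D_{N\tau}$, $|\partial_tq_\tau|\lesssim D_\tau$ and $|\partial_th_\tau|\lesssim N^{-5/4}D_\tau$. Integrating the last bound to estimate $\partial_tW_\tau$, we arrive at
\begin{equation}\label{alphat}
|\partial_t\alpha_\tau|\lesssim\beta_\tau\int_\tau^2\Big(\mathbf 1_{\{\sigma\ge N\tau\}}+N^{-5/4}\log\frac\sigma\tau\Big)\frac{j_\sigma}{U_\sigma}\frac{d\sigma}\sigma .
\end{equation}

\textbf{Step 3.} The first integral. By \eqref{Defb},
\begin{align*}
\int\partial_tb\cdot J={}&2\int_0^1\tau^\gamma\int\alpha_\tau J\cdot\nabla(\Gamma_\tau*\dv J)\,dx\,d\tau\\
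&-2\int_0^1\int\partial_t\alpha_\tau\,\nabla p_\tau\cdot J\,dx\,d\tau .
\end{align*}
The first term is at most $CN^{-1/2}K$, by Lemma \ref{Comm} and $\alpha_\tau\ge0$. By \eqref{alphat} and $|\nabla p_\tau|\lesssim\tau^{-1/2}p_{2\tau}$, the second term is bounded by a constant times
\begin{equation}\label{Second}
\int_0^2\sigma^\gamma\int\frac{\theta_\sigma}{U_\sigma}F\,(\Gamma_{2\sigma}*F)\,dx\,\frac{d\sigma}\sigma,
\end{equation}
where
\[
\theta_\sigma=\int_0^{\min(\sigma,1)}\Psi\Big(\frac\sigma\tau\Big)\beta_\tau p_{2\tau}\frac{d\tau}\tau,\qquad
\Psi(r)=\frac{\mathbf 1_{\{r\ge N\}}+N^{-5/4}\log r}{\sqrt r}.
\]
Note that $\int_1^\infty\Psi(r)\frac{dr}r\lesssim N^{-1/2}$. For $\tau\le\sigma$, \eqref{S1} gives $\beta_\tau p_{2\tau}\lesssim N^{-5/4}e^{-W_\sigma}$. Together with \eqref{S3}, these facts yield
\[
\int_0^2\theta_\sigma\frac{d\sigma}\sigma\lesssim N^{-1/2},\qquad
\frac{\theta_\sigma}{U_\sigma}\lesssim\frac{N^{-7/4}e^{-W_\sigma}}{U_{N\sigma}}=N^{1/4}\beta_\sigma .
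\]
Insert \eqref{Swap} in \eqref{Second}. For the term with $\lambda$ we use the first bound and $p_{2\sigma}\lesssim U_\sigma$. For the term with $\lambda^{-1}$ we use the second bound, \eqref{Move} and \eqref{S3}. Thus \eqref{Second} is at most $C(\lambda N^{-1/2}+\lambda^{-1}N^{1/4})K$, and we take $\lambda=N^{3/8}$.
\end{proof}

\begin{lemma}\label{Matrix}
We have $|b|\lesssim1$, $|Db-B|\lesssim N^{-1/2}$ and
\[
B\le I,\qquad\tr B=2\gamma\chi(W_0)+O(N^{-5/4}),\qquad\int\rho|\nabla B|^2\lesssim N^{-5/4}K .
\]
\end{lemma}

\begin{proof}
The first two bounds follow from \eqref{S2}, \eqref{S3} and $|\nabla p_\tau|\lesssim\tau^{-1/2}p_{2\tau}$. By the last part of \eqref{Heat}, the eigenvalues of $B$ are at most
\[
\int_0^1\alpha_\tau p_\tau\frac{d\tau}\tau\le\int_0^1\chi'(W_\tau)h_\tau\frac{d\tau}\tau=\chi(W_0)\le1 .
\]
Using $\Delta f_\tau=\partial_\tau f_\tau$ and integrating by parts in $\tau$, we get
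\begin{align*}
\tr B&=-2\alpha_1p_1+2\int_0^1(\gamma\alpha_\tau+\tau\partial_\tau\alpha_\tau)p_\tau\frac{d\tau}\tau\\
&=-2\alpha_1p_1+2\gamma\int_0^1\chi'(W_\tau)h_\tau\frac{d\tau}\tau-2\int_0^1a_\tau p_\tau\,\chi''(W_\tau)h_\tau\frac{d\tau}\tau .
\end{align*}
The middle term equals $2\gamma\chi(W_0)$. The other two are $O(N^{-5/4})$ by \eqref{S1}.

For the last assertion we write $\nabla^2f_\tau=\Gamma_{\tau/2}*\nabla^2f_{\tau/2}$. Then
\begin{align*}
|\nabla B|&\lesssim\int_0^1\beta_\tau\tau^{\gamma-1/2}\,\Gamma_\tau*|\nabla^2f_{\tau/2}|\,d\tau\\
&\le\int_0^1\beta_\tau\tau^{\gamma-1/2}f_{3\tau/2}^{1/2}\,(\Gamma_\tau*S_{\tau/2})^{1/2}d\tau .
\end{align*}
By Cauchy--Schwarz and \eqref{S3}, $|\nabla B|^2\lesssim\int_0^1\beta_\tau\tau^\gamma\,\Gamma_\tau*S_{\tau/2}\,d\tau$. Hence \eqref{Move}, \eqref{S1} and Lemma \ref{Square} give
\[
\int\rho|\nabla B|^2\lesssim\int_0^1\int\beta_\tau p_{4\tau}S_{\tau/2}\,dx\,d\tau\lesssim N^{-5/4}K .\qedhere
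\]
\end{proof}

It remains to see that the set where $\chi(W_0)<1$ carries little potential energy. This is where we use $\gamma<1$. The argument is the pointwise interpolation of Hedberg \cite{He}.

\begin{lemma}\label{Low}
We have $\int_{\{W_0<2\}}|u|^4\le\frac\delta4K+C_{\delta,N}$.
\end{lemma}

\begin{proof}
Since $U_{N\tau}\le U_\tau$,
\[
W_0\ge N^{-2}\int_0^1\frac{p_\tau}{U_\tau}\frac{d\tau}\tau=N^{-2}\log U_0 .
\]
Suppose that $W_0(x)<2$, so that $U_0(x)\le e^{2N^2}$. For $0<r\le1$, the mean of $\rho$ over the ball of center $x$ and radius $r$ is at most $Cf_{r^2}(x)\le C_Nr^{-2\gamma}$, by \eqref{S1}. The mean of $u$ over this ball differs from $u(x)$ by at most $Cr\mathcal M|\nabla u|(x)$. Thus
\[
|u(x)|\le Cr\mathcal M|\nabla u|(x)+C_Nr^{-\gamma}.
\]
The choice $r=(1+\mathcal M|\nabla u|(x))^{-1/(1+\gamma)}$ gives
\[
|u(x)|^4\le C_N\big(1+\mathcal M|\nabla u|(x)\big)^{4\gamma/(1+\gamma)} .
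\]
The exponent is less than $2$. We conclude by Young's inequality and the $L^2$ boundedness of $\mathcal M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropA}]
Let $Y=\int b\cdot J$ and $A=I-B$. For $N$ large in terms of $\delta$, Lemma \ref{Matrix} gives \eqref{Aprop}. By \eqref{Virial} and Lemmas \ref{Errors} and \ref{Matrix},
\[
Y'\le4K-4\int A[\nabla u]-2\gamma P+2\int_{\{W_0<2\}}|u|^4+CN^{-1/8}(K+P).
\]
We fix $N$ so that also $CN^{-1/8}\le\delta/2$. Since $2\gamma=2-\delta/4$, Lemma \ref{Low} yields \eqref{Ader}.
\end{proof}

\section{A virial estimate for the marginals}\label{S:marg}

We now use the hypothesis $M_0<M_*$. Set
\[
\mu=\frac{M_0}{\ell_1},\qquad\mu_1=\frac{\mu+m_Q}2,\qquad\omega=\frac{\mu_1}{m_Q},
\]
so that $\mu<\mu_1<m_Q$ and $\omega<1$.

Let $0<\vartheta<\frac18\min(1,\ell_1)$, and let $\xi=(\xi_1,\xi_2,\xi_3)\in\mathbb D^3$, where $\mathbb D$ is the closed unit disc in $\mathbb C$. For $j=1,2,3$ define the bent coordinate $\varphi_j:\T\to\R/\ell_j\Z$ by
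\[
\varphi_j(x)=x_j+\vartheta\sum_{k\ne j}\frac{\ell_k}{2\pi}\IM\big(\xi_ke^{2\pi ix_k/\ell_k}\big).
\]
If $\mathbf e_j$ denotes the $j$-th coordinate vector, then
\begin{equation}\label{Bent}
|\nabla\varphi_j-\mathbf e_j|+|\nabla^2\varphi_j|+|\nabla^3\varphi_j|\lesssim\vartheta .
\end{equation}
For a function $G$ on $\T$, let $\Pi_jG(y)$ be its integral over the fiber $\{\varphi_j=y\}$ with respect to $dx_k\,dx_l$, where $\{j,k,l\}=\{1,2,3\}$. Replacing $x_j$ by $\varphi_j$ preserves volume. Hence, for test functions $\zeta$ and vector fields $X$,
\begin{equation}\label{Push}
\int\zeta(\varphi_j)G\,dx=\int\zeta\,\Pi_jG\,dy,\qquad\big(\Pi_j(X\cdot\nabla\varphi_j)\big)'=\Pi_j(\dv X).
\end{equation}
We introduce the marginals and their Fisher information,
\[
r_j=\Pi_j\rho,\qquad\tilde r_j=\Pi_j(|\nabla\varphi_j|^4\rho),\qquad
\mathcal I_\xi=\sum_{j=1}^3\int_{\{r_j>0\}}\frac{|r_j'|^2+|\tilde r_j'|^2}{r_j}\,dy .
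\]
Both $r_j'$ and $\tilde r_j'$ vanish where $r_j=0$. The mean of $r_j$ is $M(u)/\ell_j$. It is independent of time and at most $\mu$.

\begin{proposition}\label{PropB}
For each $\xi\in\mathbb D^3$ there is a locally Lipschitz function $Z_\xi(t)$, continuous in $(\xi,t)$, such that $|Z_\xi|\lesssim K^{1/2}$ and, for almost every $t$,
\[
Z_\xi'\le(4+2\omega)K-3P+C\vartheta(K+P)+C_\vartheta(1+\mathcal I_\xi).
\]
\end{proposition}

The proof requires two lemmas.

\subsection{The weight on the circle}

Let $L^2_0$ be the space of real functions in $L^2(\R/\ell_j\Z)$ with mean zero. Our weight is an average of projections onto convex sets. Its regularity comes from a maximal function argument of the type introduced by Kinnunen \cite{Ki}.

\begin{lemma}\label{Circle}
Fix $\bar r\in(0,\mu]$. There is a Lipschitz map $\mathcal W:L^2_0\to L^2_0$ which satisfies
\begin{equation}\label{Mono}
\langle\mathcal W(R_1)-\mathcal W(R_2),R_1-R_2\rangle\ge0
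\end{equation}
and has the following property. Let $r\ge0$ be smooth with mean $\bar r$, let $R\in L^2_0$ satisfy $R'=r-\bar r$, and let $w=\mathcal W(R)$. Then $g=1-w'$ is Lipschitz, and
\begin{equation}\label{gprop}
0\le g\le\Big(2-\frac r{\mu_1}\Big)_+,\qquad\int r|g'|^2\lesssim\int_{\{r>0\}}\frac{|r'|^2}r .
\end{equation}
\end{lemma}

\begin{proof}
For $\eps\in[2\mu,2\mu_1]$, let $\mathcal P_\eps$ be the projection in $L^2$ onto the closed convex set
\[
\mathcal C_\eps=\{n\in L^2:\ n'\le\eps-\bar r\text{ as a distribution}\}.
\]
It is $1$-Lipschitz and monotone. It preserves $L^2_0$, because $\mathcal C_\eps$ is invariant under the addition of constants. Let $\nu$ be the uniform probability measure on $[2\mu,2\mu_1]$, and set
\[
\mathcal W=\frac1{\mu+\mu_1-\bar r}\int\mathcal P_\eps\,d\nu(\eps).
\]
This map is Lipschitz and satisfies \eqref{Mono}.

\textbf{Step 1.} A formula for $g$. For $h,k>0$, let $T_{h,k}$ be the continuous function of integral one which is supported in $[-h,k]$ and is affine on $[-h,0]$ and on $[0,k]$. Put
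\[
r_{h,k}(y)=\int_\R T_{h,k}(z)r(y+z)\,dz,\qquad r^*=\sup_{h,k>0}r_{h,k}.
\]
The function $r^*$ is Lipschitz, and $r^*\ge r$. We claim that, almost everywhere,
\begin{equation}\label{Proj}
(\mathcal P_\eps R)'+\bar r=\begin{cases}\eps&\text{on }\{r^*>\eps\},\\ r&\text{on }\{r^*\le\eps\}.\end{cases}
\end{equation}
Choose $H$ on $\R$ with $H''=r-\eps$. Since $\bar r<\eps$, it is bounded above, and its least concave majorant is
\[
\widehat H(y)=\sup_{h,k>0}\frac{kH(y-h)+hH(y+k)}{h+k}=H(y)+\sup_{h,k>0}\frac{hk}2\big(r_{h,k}(y)-\eps\big).
\]
The first expression shows that $-\eps\le\widehat H''\le0$. The second shows that $V=\widehat H-H\ge0$ is periodic, and that $\{V>0\}=\{r^*>\eps\}$. We have $\widehat H''=0$ on $\{V>0\}$. As $V\in W^{2,\infty}$, we also have $V''=0$ almost everywhere on $\{V=0\}$.

Let $n=R+V'$. Then $n'=\eps-\bar r+\widehat H''$, so $n\in\mathcal C_\eps$, and $n'+\bar r$ equals the right side of \eqref{Proj}. For every $n_1\in\mathcal C_\eps$,
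\[
\langle R-n,n_1-n\rangle=\langle V,n_1'-n'\rangle\le\int V(\eps-\bar r-n')=0 .
\]
Hence $n=\mathcal P_\eps R$, which proves \eqref{Proj}. Since $\int\eps\,d\nu=\mu+\mu_1$, we obtain
\[
g=\frac1{\mu+\mu_1-\bar r}\int\mathbf 1_{\{\eps\ge r^*\}}(\eps-r)\,d\nu(\eps).
\]
The denominator is at least $\mu_1$, so the first part of \eqref{gprop} holds. The formula also shows that $g$ is Lipschitz, and that
\begin{equation}\label{gder}
|g'|\lesssim\mathbf 1_{\{r^*<2\mu_1\}}\big(|r'|+|(r^*)'|\big)\quad\text{almost everywhere}.
\end{equation}

\textbf{Step 2.} The derivative of $r^*$. Let $\psi=|r'|/\sqrt r$ where $r>0$, and $\psi=0$ elsewhere. Fix $y$. Let $m_+$ and $m_-$ be the means of $r$ over $[y,y+k]$ and over $[y-h,y]$. An integration by parts gives
\[
r_{h,k}'(y)=\frac{2(m_+-m_-)}{h+k}.
\]
Since $T_{2k,2k}\ge1/(4k)$ on $[0,k]$, we have $m_+\le4r^*(y)$. On $[y,y+k]$ we have $|\sqrt r-\sqrt{r(y)}|\lesssim k\,\mathcal M\psi(y)$. Therefore
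\[
|m_+-r(y)|\lesssim k\sqrt{r^*(y)}\,\mathcal M\psi(y).
\]
The same holds for $m_-$ with $h$ in place of $k$. Thus $|r_{h,k}'|\lesssim\sqrt{r^*}\,\mathcal M\psi$, uniformly in $h$ and $k$. The second derivatives of the $r_{h,k}$ are uniformly bounded, so the same estimate holds for $(r^*)'$ wherever this derivative exists. By \eqref{gder}, $r|g'|^2\lesssim\psi^2+(\mathcal M\psi)^2$, and the second part of \eqref{gprop} follows.
\end{proof}

\subsection{The nonlinear error}

At each time we apply Lemma \ref{Circle} to $r_j$, and we call the resulting functions $w_j$ and $g_j$. We write $G_j=g_j\circ\varphi_j$. By \eqref{Push} and \eqref{gprop},
\begin{equation}\label{Gder}
\int\rho|\nabla G_j|^2dx\lesssim\int r_j|g_j'|^2dy\lesssim\mathcal I_\xi .
\end{equation}

\begin{lemma}\label{Nonlinear}
We have
\[
\sum_{j=1}^3\int G_j\big(|u|^4-4|\partial_ju|^2\big)\le2\omega K+C\vartheta(K+P)+C_\vartheta(1+\mathcal I_\xi).
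\]
\end{lemma}

\begin{proof}
We localize to regions where all three functions $G_j$ are almost constant. Choose an even function $\eta\in C_c^\infty(-\vartheta,\vartheta)$ with $0\le\eta\le1$ and $\int\eta^4\ge(1-\vartheta)\int\eta^2>0$. For $s\in[-\vartheta,2+\vartheta]^3$ and $z\in\T$, let
\[
\eta_{s,z}(x)=\prod_{j=1}^3\eta\big(G_j(x)-s_j\big)\,\eta(x_j-z_j),\qquad v=\eta_{s,z}u,
\]
where $x_j-z_j$ is taken modulo $\ell_j$. The function $v$ is supported in a cube of side $2\vartheta$, and we regard it as an element of $H^1(\R^3)$.

Put $s_j'=(s_j-\vartheta)_+\in[0,2]$, and suppose that $s_j'>0$. Then $G_j\ge s_j'$ on the support of $v$. By \eqref{gprop}, the mass of $v$ on each fiber of $\varphi_j$ is at most $\mu_1(2-s_j')$. We parametrize the fibers by $(x_k,x_l)$. The corresponding tangential derivatives are $\partial_k-(\partial_k\varphi_j)\partial_j$ and $\partial_l-(\partial_l\varphi_j)\partial_j$. Applying \eqref{GNa} on each fiber, and then Cauchy--Schwarz, we get
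\[
P(v)\le\omega(2-s_j')y_ky_l,\qquad\text{where }y_k=2\|\partial_kv\|_{L^2}+2\vartheta\|\nabla v\|_{L^2}.
\]
By Lemma \ref{Alg}, $\sum_js_j'(P(v)-y_j^2)\le\frac\omega2|y|^2$. Since $|s_j-s_j'|\le\vartheta$, it follows that
\begin{equation}\label{Cell}
\sum_{j=1}^3s_j\big(P(v)-4\|\partial_jv\|_{L^2}^2\big)\le2\omega K(v)+C\vartheta\big(K(v)+P(v)\big).
\end{equation}

Denote by $\langle\cdot\rangle$ the integral with respect to the measure $(\int\eta^2)^{-6}\,ds\,dz$. At each point $x$,
\[
\langle\eta_{s,z}^2\rangle=1,\qquad\langle s_j\eta_{s,z}^2\rangle=G_j,\qquad\langle\eta_{s,z}^4\rangle=c,\qquad\langle s_j\eta_{s,z}^4\rangle=cG_j,
\]
for a constant $c\in[1-6\vartheta,1]$. Moreover,
\[
\big||\partial_jv|^2-\eta_{s,z}^2|\partial_ju|^2\big|\le\vartheta\eta_{s,z}^2|\nabla u|^2+2\vartheta^{-1}\rho|\nabla\eta_{s,z}|^2
\]
and
\[
\langle|\nabla\eta_{s,z}|^2\rangle\le C_\vartheta\Big(1+\sum_j|\nabla G_j|^2\Big).
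\]
The lemma follows by applying $\langle\cdot\rangle$ to \eqref{Cell} and using \eqref{Gder}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropB}]
Let
\[
b=\sum_{j=1}^3w_j(\varphi_j)\nabla\varphi_j,\qquad Z_\xi=\int b\cdot J=\sum_{j=1}^3\int w_j\,\Pi_j(J\cdot\nabla\varphi_j)\,dy .
\]
Each $w_j$ has mean zero and $|w_j'|\le1$. Hence $|b|\lesssim1$ and $|Z_\xi|\lesssim K^{1/2}$. The continuity in $(\xi,t)$ follows from that of $\mathcal W$.

Let $R_j\in L_0^2$ be the primitive of $r_j-M(u)/\ell_j$. By \eqref{Push} and the conservation law for $\rho$, the function $\partial_tR_j+\Pi_j(J\cdot\nabla\varphi_j)$ is constant in $y$. The curve $t\mapsto w_j=\mathcal W(R_j)$ is locally Lipschitz in $L^2_0$, so it is differentiable almost everywhere. By \eqref{Mono},
\[
\int\partial_tw_j\,\Pi_j(J\cdot\nabla\varphi_j)\,dy=-\langle\partial_tw_j,\partial_tR_j\rangle\le0 .
\]
Thus $Z_\xi$ is locally Lipschitz, and $Z_\xi'$ is at most the right side of \eqref{Virial}.

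By \eqref{Bent}, $Db=\sum_j(1-G_j)\mathbf e_j\otimes\mathbf e_j+O(\vartheta)$. So the first two terms in \eqref{Virial} add up to
\[
4K-3P+\sum_{j=1}^3\int G_j\big(|u|^4-4|\partial_ju|^2\big)+O\big(\vartheta(K+P)\big),
\]
which we estimate by Lemma \ref{Nonlinear}. For the last term in \eqref{Virial}, we note that
\begin{gather*}
\nabla\dv b=-\sum_jg_j'(\varphi_j)|\nabla\varphi_j|^2\nabla\varphi_j+O(\vartheta),\\
|\nabla\varphi_j|^2\nabla\varphi_j\cdot\nabla\rho=\dv\big(\rho|\nabla\varphi_j|^2\nabla\varphi_j\big)+O(\rho).
\end{gather*}
By \eqref{Push}, Cauchy--Schwarz and \eqref{Gder},
\[
\Big|\int\nabla\dv b\cdot\nabla\rho\Big|\lesssim\sum_j\int|g_j'|\big(|\tilde r_j'|+r_j\big)dy+\vartheta K^{1/2}\lesssim1+\mathcal I_\xi+\vartheta K .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{ThMain}}\label{S:main}

We link the two virial estimates by the next lemma. The derivative of a marginal can be computed along any vector field transversal to the fibers, and we choose the direction which is controlled by $A$. The bending makes this direction transversal for most $\xi$. We write $\mathbb E$ for the average over $\xi\in\mathbb D^3$ with respect to Lebesgue measure.

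\begin{lemma}\label{Fisher}
Let $A$ be a $C^1$ field of symmetric matrices, independent of $\xi$, with $A\ge0$ and $\frac12\le\tr A\le4$. Then, for $0<\kappa<1$,
\[
\mathbb E\,\mathcal I_\xi\lesssim\frac1\kappa\int A[\nabla u]+\frac{\sqrt\kappa}\vartheta K+\frac1{\kappa^4}\Big(1+\int\rho|\nabla A|^2\Big).
\]
\end{lemma}

\begin{proof}
Fix $j$, and put
\[
n=\nabla\varphi_j,\qquad A_\kappa=A+\kappa I,\qquad X=\frac{A_\kappa n}{A_\kappa n\cdot n}.
\]
Then $X\cdot n=1$. Since $|n|\ge1$, we have $|X|+|\nabla X|\lesssim\kappa^{-2}(1+|\nabla A|)$. By \eqref{Push},
\[
r_j'=\Pi_j\dv(\rho X),\qquad\tilde r_j'=\Pi_j\dv(|n|^4\rho X).
\]
Cauchy--Schwarz on each fiber gives
\[
\int_{\{r_j>0\}}\frac{|r_j'|^2+|\tilde r_j'|^2}{r_j}\,dy\lesssim\int|X\cdot\nabla u|^2+\kappa^{-4}\int\rho\,(1+|\nabla A|^2).
\]
By Cauchy--Schwarz for the quadratic form $A_\kappa$,
\[
|X\cdot\nabla u|^2\le\frac{A_\kappa[\nabla u]}{A_\kappa n\cdot n}\le\frac{A[\nabla u]}\kappa+\frac\kappa{\kappa+An\cdot n}|\nabla u|^2 .
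\]

It remains to average the last fraction at a fixed point $x$. Let $e=(e_1,e_2,e_3)$ be a unit eigenvector for the largest eigenvalue of $A(x)$. Then $An\cdot n\ge\frac16(e\cdot n)^2$. We have $n_j=1$. The other two components $n_k=\vartheta\RE(\xi_ke^{2\pi ix_k/\ell_k})$ are independent random variables, bounded by $\vartheta$, whose densities are at most $1/\vartheta$.

If $|e_j|\ge\frac12$, then $|e\cdot n|\ge\frac14$. Otherwise $|e_k|\ge\frac12$ for some $k\ne j$, and $e\cdot n$ has a density bounded by $2/\vartheta$. In both cases
\[
\mathbb E\,\frac\kappa{\kappa+An\cdot n}\lesssim\frac{\sqrt\kappa}\vartheta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThMain}]
\textbf{Step 1.} A coercive virial estimate. Let $\eps=(1-\omega)/9$. We choose the parameters in the order $\vartheta,\kappa,\delta$.

First fix $\vartheta$ so that $C\vartheta\le\eps$ in Proposition \ref{PropB}. Next fix $\kappa$ so small that the term containing $\sqrt\kappa$ in Lemma \ref{Fisher} contributes at most $\eps K$ to $C_\vartheta\,\mathbb E\,\mathcal I_\xi$. Then there is a constant $\Lambda>0$ such that, for every $\delta\in(0,1)$ and the matrix field $A$ of Proposition \ref{PropA},
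\[
(\mathbb E\,Z_\xi)'\le(4+2\omega)K-3P+2\eps(K+P)+4\Lambda\int A[\nabla u]+\Lambda(1+\delta K)
\]
in the sense of distributions. Finally fix $\delta$ with $2\Lambda\delta\le\eps$, and set
\[
Z=\mathbb E\,Z_\xi+\Lambda Y .
\]
All the parameters now depend only on $M_0$ and $\T$, and $|Z|\lesssim K^{1/2}$. When we add $\Lambda$ times \eqref{Ader}, the terms with $A$ cancel:
\[
Z'\le(4+2\omega)K-3P+\Lambda(4K-2P)+3\eps(K+P)+C .
\]
Substituting $P=2K-4E$, we obtain
\begin{equation}\label{Final}
Z'\le-(1-\omega)K+c_0(E+E_0),
\end{equation}
where $c_0=12+8\Lambda-12\eps>0$ and $E_0=C/c_0$.

\textbf{Step 2.} Conclusion. Let $\phi(t)=(t-t_1)^2(t_2-t)^2$. On $[t_1,t_2]$ we have $|\phi'|\le2T\sqrt\phi$, and the integral of $\phi$ equals $T^5/30$. Multiplying \eqref{Final} by $\phi$ and integrating by parts, we find
\begin{align*}
(1-\omega)\int_{t_1}^{t_2}\phi K\,dt&\le CT\int_{t_1}^{t_2}\sqrt{\phi K}\,dt+\frac{c_0}{30}(E+E_0)T^5\\
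&\le\frac{1-\omega}2\int_{t_1}^{t_2}\phi K\,dt+CT^3+\frac{c_0}{30}(E+E_0)T^5 .
\end{align*}
This is \eqref{Main} for smooth solutions. For a general solution, we approximate $u(t_1)$ in $H^1$ by smooth functions of mass at most $M_0$ and use Proposition \ref{LWP}.

The left side of \eqref{Main} is nonnegative. So if $E<-E_0$, the length $T$ of any compact subinterval of the lifespan satisfies $C_2(|E|-E_0)T^2\le C_1$. This proves (i). To obtain (ii), we apply \eqref{Main} on $[t-1,t+2]$.
\end{proof}

\section{Proof of Theorem \ref{ThFail}}\label{S:fail}

The solutions are independent of $x_1$. They are obtained from Dirichlet ground states on a rectangle by a reflection and a Galilean boost. For such ground states on bounded domains see Fibich and Merle \cite{FM}.

\begin{proof}[Proof of Theorem \ref{ThFail}]
Let $\Omega=(-\frac{\ell_2}2,\frac{\ell_2}2)\times(-\frac{\ell_3}2,\frac{\ell_3}2)$, and let $\mathcal H$ be the space of real functions in $H^1_0(\Omega)$ which are even in each variable. Denote by $E_\Omega$ the energy on $\Omega$, and for $0<m<m_Q$ set
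\[
e(m)=\inf\{E_\Omega(v):\ v\in\mathcal H,\ \|v\|_{L^2}^2=m\}.
\]
By \eqref{GN}, $E_\Omega(v)\ge\frac12(1-m/m_Q)\|\nabla v\|_{L^2}^2$ on the constraint set. Thus $e(m)\ge0$, and by Rellich's theorem the infimum is attained at some $v_m$.

The function $Q$ has zero energy and decays exponentially. Cutting off $\lambda Q(\lambda\,\cdot)$ for large $\lambda$ and normalizing, we get elements of $\mathcal H$ with mass $m_Q$ and arbitrarily small energy. Their multiples show that $e(m)\to0$ as $m\nearrow m_Q$.

We claim that $\|\nabla v_m\|_{L^2}\to\infty$ as $m\nearrow m_Q$. If not, a subsequence converges weakly in $H^1_0(\Omega)$, and strongly in $L^2$ and $L^4$, to a function of mass $m_Q$ and nonpositive energy. Its extension by zero gives equality in \eqref{GN}. This is impossible, because $Q$ vanishes nowhere.

The minimizer solves $-\Delta v_m+\lambda_mv_m=v_m^3$ in $\Omega$ for some $\lambda_m\in\R$. Extend it to $\R^2$ by
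\[
v_m(x_2+\ell_2,x_3)=v_m(x_2,x_3+\ell_3)=-v_m(x_2,x_3).
\]
As $v_m$ is even in each variable, this is the odd reflection across the sides of $\Omega$. The extension therefore solves the same equation on $\R^2$, and it is smooth. With $x'=(x_2,x_3)$ and $k=(\pi/\ell_2,\pi/\ell_3)$, the function
\[
u_m(t,x)=e^{i(\lambda_m-|k|^2)t+ik\cdot x'}\,v_m(x'-2kt)
\]
is periodic and is a global solution of \eqref{NLS}. For all $t$,
\begin{gather*}
M(u_m)=\ell_1m,\qquad E(u_m)=\ell_1\big(e(m)+\tfrac12|k|^2m\big),\\
\|\nabla u_m(t)\|_{L^2}^2=\ell_1\big(\|\nabla v_m\|_{L^2(\Omega)}^2+|k|^2m\big).
\end{gather*}
The theorem follows by taking a sequence $m\nearrow m_Q$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An}
C.~Antonini.
\newblock Lower bounds for the $L^2$ minimal periodic blow-up solutions of critical nonlinear Schr\"odinger equation.
\newblock {\em Differential Integral Equations}, 15:749--768, 2002.

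\bibitem{Bo93}
J.~Bourgain.
\newblock Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I.
\newblock {\em Geom. Funct. Anal.}, 3:107--156, 1993.

\bibitem{Bo07}
J.~Bourgain.
\newblock On Strichartz's inequalities and the nonlinear Schr\"odinger equation on irrational tori.
\newblock In {\em Mathematical Aspects of Nonlinear Dispersive Equations}, Ann. of Math. Stud. 163, pages 1--20. Princeton University Press, 2007.

\bibitem{BGT}
N.~Burq, P.~G\'erard and N.~Tzvetkov.
\newblock Two singular dynamics of the nonlinear Schr\"odinger equation on a plane domain.
\newblock {\em Geom. Funct. Anal.}, 13:1--19, 2003.

\bibitem{CKSTT}
J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao.
\newblock Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$.
\newblock {\em Comm. Pure Appl. Math.}, 57:987--1014, 2004.

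\bibitem{Do}
B.~Dodson.
\newblock Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state.
\newblock {\em Adv. Math.}, 285:1589--1618, 2015.

\bibitem{FM}
G.~Fibich and F.~Merle.
\newblock Self-focusing on bounded domains.
\newblock {\em Phys. D}, 155:132--158, 2001.

\bibitem{Gl}
R.~T. Glassey.
\newblock On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations.
\newblock {\em J. Math. Phys.}, 18:1794--1797, 1977.

\bibitem{GOW}
Z.~Guo, T.~Oh and Y.~Wang.
\newblock Strichartz estimates for Schr\"odinger equations on irrational tori.
\newblock {\em Proc. Lond. Math. Soc.}, 109:975--1013, 2014.

\bibitem{He}
L.~I. Hedberg.
\newblock On certain convolution inequalities.
\newblock {\em Proc. Amer. Math. Soc.}, 36:505--510, 1972.

\bibitem{HR10}
J.~Holmer and S.~Roudenko.
\newblock Divergence of infinite-variance nonradial solutions to the 3D NLS equation.
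\newblock {\em Comm. Partial Differential Equations}, 35:878--905, 2010.

\bibitem{HR11}
J.~Holmer and S.~Roudenko.
\newblock A class of solutions to the 3D cubic nonlinear Schr\"odinger equation that blow up on a circle.
\newblock {\em Appl. Math. Res. Express}, 2011:23--94, 2011.

\bibitem{Ka}
O.~Kavian.
\newblock A remark on the blowing-up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations.
\newblock {\em Trans. Amer. Math. Soc.}, 299:193--203, 1987.

\bibitem{Ki}
J.~Kinnunen.
\newblock The Hardy--Littlewood maximal function of a Sobolev function.
\newblock {\em Israel J. Math.}, 100:117--124, 1997.

\bibitem{Kw}
M.~K. Kwong.
\newblock Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$.
\newblock {\em Arch. Rational Mech. Anal.}, 105:243--266, 1989.

\bibitem{Ma}
Y.~Martel.
\newblock Blow-up for the nonlinear Schr\"odinger equation in nonisotropic spaces.
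\newblock {\em Nonlinear Anal.}, 28:1903--1908, 1997.

\bibitem{OT90}
T.~Ogawa and Y.~Tsutsumi.
\newblock Blow-up of solutions for the nonlinear Schr\"odinger equation with quartic potential and periodic boundary condition.
\newblock In {\em Functional-Analytic Methods for Partial Differential Equations}, Lecture Notes in Math. 1450, pages 236--251. Springer, 1990.

\bibitem{OT91}
T.~Ogawa and Y.~Tsutsumi.
\newblock Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation.
\newblock {\em J. Differential Equations}, 92:317--330, 1991.

\bibitem{PV}
F.~Planchon and L.~Vega.
\newblock Bilinear virial identities and applications.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 42:261--290, 2009.

\bibitem{SZ}
Q.~Su and Z.~Zhao.
\newblock Scattering below the ground state for the three-dimensional focusing energy-critical NLS.
\newblock {\em Preprint arXiv:2609.30228}, 2026.

\bibitem{Vi}
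C.~Villani.
\newblock A short proof of the ``concavity of entropy power''.
\newblock {\em IEEE Trans. Inform. Theory}, 46:1695--1696, 2000.

\bibitem{We}
M.~I. Weinstein.
\newblock Nonlinear Schr\"odinger equations and sharp interpolation estimates.
\newblock {\em Comm. Math. Phys.}, 87:567--576, 1983.

\bibitem{Ya}
B.~Yang.
\newblock Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation.
\newblock {\em Preprint arXiv:2611.40675}, 2026.

\bibitem{Zw}
I.~Zwiers.
\newblock Standing ring blowup solutions for cubic nonlinear Schr\"odinger equations.
\newblock {\em Anal. PDE}, 4:677--727, 2011.

\bibitem{A1}
Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$.
\newblock {\em Preprint arXiv:2612.14554}, 2026.

\bibitem{A2}
Finite-time blowup for the focusing mass-critical NLS with negative energy.
\newblock {\em Preprint arXiv:2612.38282}, 2026.

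\end{thebibliography}

\end{document}
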